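\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newcounter{proc}[section]
\newcommand{\proc}[1]{\par\medskip\stepcounter{proc}\noindent
  {\bf\thesection.\arabic{proc}\quad #1}\quad}
\newcommand{\C}{\mathbb C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\End}{\operatorname{End}}

\title{Amenability and good groups in 4--manifold topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
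\maketitle

\begin{abstract}
We prove that a group is good, in the sense required by the disk embedding
theorem for topological 4--manifolds, if and only if it is amenable. In
particular the surgery and s--cobordism theorems hold for all amenable
fundamental groups.
\end{abstract}

A group $\pi$ is \emph{good} if an immersed capped grope can always be traded
for an immersed disk whose double point loops die in $\pi$. This is the
hypothesis under which the disk embedding theorem, and with it 4--dimensional
surgery and the 5--dimensional s--cobordism theorem, are proved
\cite{FQ,BKKPR}. Freedman showed that elementary amenable groups are good
\cite{F}. Freedman--Teichner \cite{FT} and Krushkal--Quinn \cite{KQ} added the
groups of subexponential growth, and so the class $\mathcal{SG}$ generated from
these by extensions and direct limits.

There have been two recent advances. Krushkal \cite{K2} showed that groups of
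finite collision rank are good. This gave the first examples outside
$\mathcal{SG}$. They are not finitely presented, and he asked about finitely
presented ones. In the other direction, preprints of OpenAI \cite{O1,O2} show
that a group containing a nonabelian free group is not good. Here we determine
the class of good groups.

\begin{thmA}
Let $G$ be a compact capped grope of height at least $3/2$, properly immersed
in a 4--manifold $M$, and let $\pi_1M\to\pi$ be a homomorphism to an amenable
group. Then a regular homotopy rel boundary, within the image of the thickened
grope, takes the total contraction of $G$ to an immersion all of whose double
point loops are trivial in $\pi$.
\end{thmA}

\begin{thmB}
If $\pi$ is not amenable, there are a properly immersed disk-like capped grope
$G$ of height $3/2$ and a homomorphism $\pi_1G\to\pi$ such that the attaching
circle bounds no immersed disk in $G$ with double point loops trivial in $\pi$.
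\end{thmB}

\begin{corollary}
A group is good if and only if it is amenable.
\end{corollary}

Theorem A is the theorem of \cite{KQ} with amenability in place of
subexponential growth. It applies to the finitely presented amenable group
outside $\mathcal{SG}$ of Bartholdi and Vir\'ag \cite{BV}, so it gives new
fundamental groups of compact 4--manifolds for which surgery works. Theorem B
applies to nonamenable groups with no free subgroups, such as the finitely
presented ones of \cite{OS}. It concerns the disk property itself; we do not
claim that surgery fails for each nonamenable group.

The idea for Theorem A is this. After splitting, the intersections near a
branch of the grope look like a trivalent tree mapped into $\pi$. Where the map
is not injective, branches can be eliminated by the method of \cite{KQ}. In a
group of exponential growth the map may be injective. We then use a F\o lner
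set to pick an edge at each vertex, by a local rule, so that no edge is picked
twice. Contracting across the corresponding caps creates no intersections at
all. Picking edges in this way is the sinkless orientation problem of
\cite{Br}, and our averaging is related to the flows of \cite{BW}.

For Theorem B we attach a disk problem to each finite bipartite graph, and show
that it is solvable only if the graph has at most twice as many edges as
vertices. If a nonamenable group were good, a randomly labeled graph of large
girth would violate this bound. This use of a graph in place of a free subgroup
is in the spirit of \cite{GL}. The proof of the bound adapts the obstruction of
\cite{O1,O2}, which treat graphs with one or two vertices. Its main ingredients
are due to those papers: walls with torus boundary, conjugated triple
commutators, Chern--Simons potentials and their algebraic replacement, and the
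tensor argument in positive characteristic. We need arbitrary graphs, so we
give a full proof and use no statement from those preprints.

\section{Definitions}

\proc{Gropes and labels}
Our terminology is that of \cite[Section 1]{KQ}. Gropes are capped and come
with their 4--dimensional thickenings. A \emph{branch} is a dual pair of
subgropes attached to the base surface. Height at least $3/2$ means that no
branch consists of just two caps. In a proper immersion the only singularities
are transverse intersections among caps.

We assume the grope is modeled on a union of disks. For a general surface,
choose in each component a disk containing all the branches, and take double
point loops in these disks. Fix a lift of each component to the $\pi$--cover of
$M$. A \emph{dart} $q$ is a double point with an ordering of its sheets. It
\emph{lies on} the first sheet, and $\bar q\ne q$ is the dart with the other
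ordering. The \emph{label} $g(q)\in\pi$ is the element such that the lifted
first sheet meets the $g(q)$--translate of the lifted second sheet there. Thus
$g(\bar q)=g(q)^{-1}$. For Theorem A we want an immersed surface with all labels
equal to $1$.

\proc{Moves}
Contract upper stages until each branch is a cap dual to a capped surface, and
split these surfaces into tori \cite[2.3]{KQ}. Each branch now has three caps,
which we number $1,2,3$. We use four moves from \cite[2.1--2.3]{KQ} and
\cite[2.5]{FQ}. None changes the regular homotopy class rel boundary of the
total contraction.

\begin{itemize}
\item \emph{Contracting} a branch across one of its caps deletes the branch and
inserts parallel copies of that cap into the base.
\item \emph{Splitting} starts from a division of the darts on a cap $c$ into
two sets, and replaces the branch by two branches. Each has one of the two
parts of $c$, and parallel copies of the other two caps.
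\item Let $c\neq c'$ be caps of a branch $B$, with $c'$ embedded. Sheets of the
base that cross $c$ can be \emph{pushed across} $c'$. This removes their
intersections with $c$ and inserts disjoint parallel copies of $c'$, which
account for all new intersections. In the cover, a sheet that crossed a given
lift of $B$ receives copies of $c'$ from the same lift.
\item A sheet of the base that crosses a cap can be \emph{pushed down}. This
replaces the intersection by self-intersections of the base with the same
label.
\end{itemize}

\proc{Good groups}
A group $\pi$ is good if, for every properly immersed disk-like grope $G$ of
height $3/2$ and every homomorphism $\pi_1G\to\pi$, the framed attaching circle
bounds an immersed disk in $G$ with double point loops trivial in $\pi$
\cite{FT,BKKPR}. The framing is not used in the next lemma, or anywhere in the
proof of Theorem B.

\begin{lemma}
Let $\pi$ be good, and let $G$ be a properly immersed grope of height $3/2$
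modeled on a finite union of disks, with a homomorphism to $\pi$. Then the
attaching circles bound immersed disks in $G$ whose lifts to the $\pi$--cover
are pairwise disjoint.
\end{lemma}

\begin{proof}
Raise the height to $3$ \cite[2.7]{FQ}. Taking the components in turn, contract
the top stage of one symmetrically and push the caps of the later ones off the
contraction \cite[2.3]{FQ}. This gives disjoint gropes of height $2$. Contract
to height $3/2$ and apply the definition to each.
\end{proof}

\section{Patterns and splitting}

Fix a properly immersed grope $G$ whose branches have three caps, and let
$\Sigma\subset\pi$ be its finite set of labels.

\proc{Patterns}
A \emph{descendant} of $G$ is a grope $G'$ obtained by the moves of 1.2, whose
only singularities are intersections among caps and self-intersections of the
base with label $1$. Its branches, and the darts on its caps, map to those of
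$G$. This map preserves incidence, cap numbers, labels and the involution
$q\mapsto\bar q$. Splitting a descendant gives a descendant, and so does
contracting across a cap with no darts. We call it \emph{pruning} to repeat the
latter until every cap has a dart.

A \emph{pattern} in $G'$ is a rooted trivalent tree with a branch at each
vertex and a dart on each oriented edge. Opposite orientations carry darts
$q,\bar q$, and the three edges leaving a vertex carry darts on the three caps
of its branch. Let $\cP$ be the space of isomorphism classes of patterns in
$G$, two being close when they agree on a large ball. It is compact and totally
disconnected. Write $x_v$ for the pattern $x$ with its root moved to the vertex
$v$. If $v$ is specified by the cap numbers along the path from the root, then
$x\mapsto x_v$ is a local homeomorphism. A subset of $\cP$ is \emph{invariant}
if it is closed under moving the root.

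The patterns in $G'$ project to a closed invariant set $\cP(G')\subset\cP$.
Those rooted at a branch $B$ project to a subset $\cP_B$. Suppose $G'$ is
pruned. Then any walk from branch to branch through intersection points, which
never leaves a branch by the cap through which it entered, extends to a
pattern. In particular, if $\cP(G')$ is empty then $G'$ has no branches, and is
the immersion required in Theorem A.

\proc{Splitting}
The following is a form of the $n$--types of \cite[2.5]{KQ}.

\begin{lemma}
Let $f$ be a locally constant function on $\cP$. Any descendant can be split
and pruned so that $f$ is constant on each $\cP_B$. This does not enlarge
$\cP(G')$.
\end{lemma}

\begin{proof}
Suppose the darts on the caps are colored, and let new darts inherit colors.
Let $n_i(B)$ be the number of colors on cap $i$ of $B$, or $1$ if there are
none. Splitting a cap between two sets of colors lowers
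$\sum_B(n_1n_2n_3-1)$, since no cap gains a color. So finitely many splittings
make each cap monochrome.

Suppose the ball of radius $r$ about the root is constant on each $\cP_B$, as
it is for $r=0$. Prune, and color each dart $q$ by its image in $G$ together
with the $r$--ball of the branch containing $\bar q$. Once the caps are
monochrome, the $(r+1)$--ball is constant on each $\cP_B$. By compactness $f$
depends only on a ball of some fixed radius.
\end{proof}

\proc{Attainable sets}
A closed invariant set $Z\subset\cP$ is \emph{attainable} if each of its
neighborhoods contains $\cP(G')$ for some descendant $G'$. The whole space is
attainable. By compactness, so is the intersection of a chain of attainable
sets. Hence there is a minimal one, and we must show that it is empty.

A clopen set $U\subset\cP$ is \emph{removable near} $Z$ if $Z$ has an open
neighborhood $O$ with this property: whenever $\cP(G')\subset O$, there is a
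descendant $G''$ with $\cP(G'')\subset\cP(G')\smallsetminus U$.

\begin{lemma}
If $Z$ is a minimal attainable set and $U$ is removable near $Z$, then
$U\cap Z=\emptyset$.
\end{lemma}

\begin{proof}
Let $W$ be the closed invariant set of patterns $x$ with no $x_v$ in $U$. Let
$O'$ be an open neighborhood of $Z\cap W$. Choose $G'$ with $\cP(G')$ inside
$O\cap(O'\cup(\cP\smallsetminus W))$, which is a neighborhood of $Z$. Since
$\cP(G'')$ is invariant it lies in $W$, and hence in $O'$. So $Z\cap W$ is
attainable, and equals $Z$.
\end{proof}

\section{Amenable groups}

If $\pi$ is amenable, F\o lner's criterion gives a finite set $\Phi\subset\pi$
with
\[
 |\Phi s\cap\Phi|>\tfrac23|\Phi|\qquad\text{for all }s\in\Sigma.
\]
This is all that we use. For a vertex $v$ of a pattern, let $\gamma(v)\in\pi$
be the product of the labels along the path from the root to $v$. The pattern
is \emph{injective} if $\gamma$ is.

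\begin{lemma}
There is a rule which picks an edge at each vertex of each injective pattern,
so that no edge is picked at both ends. The choice at $v$ depends only on the
ball of radius $|\Phi|$ about $v$.
\end{lemma}

\begin{proof}
Order $\Phi$. For $h\in\pi$, consider the finite forest spanned by the vertices
with $\gamma(v)\in h\Phi$. In each component find the vertex for which
$h^{-1}\gamma(v)$ is least, and direct all edges of the component away from it.
For adjacent $v,w$ let $n(v,w)$ be the number of $h$ for which the edge $vw$
lies in the forest and is directed from $v$ to $w$. If $s$ is the label of the
edge, then
\[
 n(v,w)+n(w,v)=|\Phi s\cap\Phi|>\tfrac23|\Phi|.
\]
A vertex $v$ lies in $|\Phi|$ of the forests, and has at most one incoming edge
in each. So $\sum_w n(w,v)\le|\Phi|$, and some neighbor $w$ has
$n(w,v)\le|\Phi|/3$. Pick the edge to such a neighbor, using the least cap
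number. Then $n(v,w)>|\Phi|/3$, so $w$ does not pick this edge.

Moving the root translates $\gamma$ on the left, which does not change $n$.
Each component has at most $|\Phi|$ vertices, so the rule is local as claimed.
\end{proof}

\section{Proof of Theorem A}

Let $Z$ be a minimal attainable set, and suppose it is not empty.

\proc{Picking caps}
\begin{lemma}
Let $V$ be clopen in $Z$, and let $s\colon V\to\{1,2,3\}$ be a locally constant
choice of an edge at the root. Suppose that for each $x\in V$ the other end $v$
of the chosen edge has $x_v\in V$, and that $s(x_v)$ is a different edge. Then
$V$ is empty.
\end{lemma}

\begin{proof}
Extend $s$ to a locally constant function on a clopen set $U\subset\cP$ with
$U\cap Z=V$, and put $s=0$ outside $U$. The patterns which lie outside $U$, or
satisfy the hypothesis with $U$ in place of $V$, form an open neighborhood $O$
of $Z$. Given $G'$ with $\cP(G')\subset O$, split and prune so that $s$ is
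constant on each $\cP_B$. Contract every branch with $s\ne0$ across its cap
$s$. Such a cap meets only caps that are discarded in these contractions, so
the base gains no intersections. Thus $U$ is removable near $Z$, and Lemma 2.3
applies.
\end{proof}

\proc{Paths with trivial product}
The next argument follows \cite[4.2]{KQ}.

\begin{lemma}
Suppose $y\in Z$ has a path $v_0,\dots,v_m$ from the root, with $m\geq1$ and
$\gamma(v_m)=1$. Then the patterns $y_{v_i}$ are not all distinct.
\end{lemma}

\begin{proof}
Suppose they are distinct, and give them disjoint clopen neighborhoods $U_i$.
Choose a clopen neighborhood $U$ of $y$ on which the darts $q_1,\dots,q_m$
along the path are constant, and on which $x_{v_i}\in U_i$. We show that $U$ is
removable, contradicting Lemma 2.3.

Split and prune a given descendant so that the indicator functions of $U$ and
the $U_i$ are constant on each $\cP_B$. Let $\cB_0$ consist of the branches with
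$\cP_B\subset U$. Inductively, for $i<m$, the \emph{exit} of a branch in
$\cB_i$ is its cap with the number of the cap containing $q_{i+1}$. The caps
which meet these exits are called \emph{entrances}, and their branches form
$\cB_{i+1}$.

Walks from $\cB_0$ through successive exits extend to patterns in $U$. So every
dart on an exit of $\cB_i$ maps to $q_{i+1}$, and $\cP_B\subset U_i$ for
$B\in\cB_i$. The families $\cB_i$ are therefore disjoint, and the entrance and
exit of a branch are different caps. It follows that no exit meets an exit,
itself included.

Contract the branches of $\cB_0$ across their exits. The base now crosses the
entrances of $\cB_1$, with label $g(q_1)$, and no other caps. Push these sheets
across the exits of $\cB_1$. They now cross only the entrances of $\cB_2$, with
label $g(q_1)g(q_2)$. Continue in this way. No self-intersections of the base
arise, because the exits are embedded and disjoint. At the end the base crosses
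only the entrances of $\cB_m$, with label $\gamma(v_m)=1$, and we push these
sheets down. The result is a descendant from which $\cB_0$ has been deleted,
with no new intersections among caps.
\end{proof}

\proc{Conclusion}
If every pattern in $Z$ is injective, the rule of Section 3 contradicts Lemma
4.1 with $V=Z$. Otherwise some nonempty open subset of $Z$ has a fixed path of
darts with trivial product, starting at the root. By Lemma 4.2 this open set is
covered by finitely many closed conditions $y_{v_i}=y_{v_j}$, so one of them
holds on a nonempty open subset of $Z$. Moving the root, we get a nonempty open
$V\subset Z$ and a path $v_0,\dots,v_n$, with fixed darts, such that
$y_{v_n}=y$ for all $y\in V$. Choose these with $n\ge1$ least.

For $0\le i<j<n$ the condition $y_{v_i}=y_{v_j}$ then defines a closed nowhere
dense subset of $V$. So we can shrink $V$ to a nonempty clopen set for which
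the sets $V_i=\{y_{v_i}:y\in V\}$, $0\le i<n$, are disjoint. On $V_i$ pick the
edge $v_iv_{i+1}$. Its other end has pattern in $V_{i+1}$, where $V_n=V_0$.

That end picks a different edge. This is clear unless $i=n-1$. In that case
failure would mean that the automorphism of $y$ taking $v_0$ to $v_n$ takes
$v_1$ to $v_{n-1}$. For $n=1$ this gives a dart with $q=\bar q$. For $n=2$ it
puts the same dart on two edges at $v_1$. For $n\ge3$ it contradicts
$V_1\cap V_{n-1}=\emptyset$. So Lemma 4.1 applies to $\bigcup V_i$, and gives a
contradiction. Hence $Z$ is empty, and Theorem A follows from 2.1. \qed

\section{Handlebodies over graphs}

\proc{The model}
Let $\Gamma$ be a locally finite directed graph. Take a copy $O_v$ of
$\natural^9\,S^1\times D^3$ for each vertex, and a copy $H_e$ of
$D^2\times D^2$ for each edge. Attach $H_e$ to the piece at its initial vertex
along a small 3--ball in $S^1\times D^2$, and to the piece at its terminal
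vertex along a small 3--ball in $D^2\times S^1$. Keep these balls away from the
cores and boundaries of the solid tori. We get an oriented 4--dimensional
1--handlebody $X_\Gamma$.

The tori $T_e=S^1\times S^1$ cut $\partial X_\Gamma$ into pieces $K_v$. Each is
the connected sum of $\partial O_v$ with one solid torus for each half-edge $h$
at $v$. Join a basepoint in $\partial O_v$ by standard arcs to the points
$(1,1)\in T_e$. Then $\pi_1K_v$ is free on loops $c_1,\dots,c_9$ in
$\partial O_v$ and the longitudes $x_h$ of the solid tori. The curve
$\alpha_e=S^1\times1$ is the longitude at the initial end of $e$, and bounds
the disk $D^2\times1$ at the terminal end. For $\beta_e=1\times S^1$ the ends
are reversed.

Consider a disk-like grope with one branch and three caps. By the standard
handle description \cite[Chapter 13]{BKKPR}, its thickened body is $U\times I$,
where $U$ consists of three solid tori joined by a thickened tripod. The caps
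are attached along the solid tori in $U\times1$. The attaching circle
represents a word $w(x_1,x_2,x_3)$ which is a triple commutator of conjugates
of the $x_i^{\pm1}$. So $w$ becomes trivial when any one $x_i$ does, and
\[
 w(1+X_1,1+X_2,1+X_3)=1\pm[X_1,[X_2,X_3]]+\text{terms of higher degree}.
\]
A \emph{test word} at $v$ is an element
\[
 w\bigl(c_{j_1}x_{h_1}c_{j_1}^{-1},\ c_{j_2}x_{h_2}c_{j_2}^{-1},\
 c_{j_3}x_{h_3}c_{j_3}^{-1}\bigr)\in\pi_1K_v,
\]
where $h_1,h_2,h_3$ are distinct half-edges at $v$ and the $j_i$ are arbitrary.

\proc{Fillings}
Let $\Gamma'\to\Gamma$ be a regular cover of a finite graph. A \emph{filling}
over $\Gamma'$ is an equivariant family of maps of disks into $X_{\Gamma'}$,
one for each test word at each vertex $v$ of $\Gamma'$. The boundary of the
disk represents the word in the interior of $K_v$, and the rest of the disk
lies in the interior of $X_{\Gamma'}$. Disks belonging to different vertices
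must be disjoint.

\begin{lemma}
Let $\pi$ be good and $\Sigma\subset\pi$ finite. Regard the Cayley graph, with
edges $g\to gs$ for $s\in\Sigma$, as a $\pi$--cover of a graph with one vertex.
There is a filling over it, in which each boundary loop avoids the solid tori
not named in its word.
\end{lemma}

\begin{proof}
Work over the graph with one vertex, and write $K$ for its boundary piece. For
each test word take three new parallel copies of the disks $D^2\times0$ or
$0\times D^2$ belonging to $h_1,h_2,h_3$. Join their boundaries by a tripod in
$K$ that realizes the three conjugations and avoids the other solid tori.
Thicken to get disjoint copies of $U$ in $K$, with the solid tori of $U$ framed
by the disks.

Take a collar of the boundary with coordinate $[0,1]$. The sets
$U\times[\frac12,1]$, together with the parts of the disks outside the collar,
form a properly immersed grope modeled on a union of disks. Lemma 1.3 gives
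disks in it with pairwise disjoint lifts. Each attaching circle is homotopic
into $U\times\frac12$ in the boundary of its thickened body, away from the
caps. It can then be moved along the collar to $K$. Extending the disks by these
homotopies gives the filling.
\end{proof}

\proc{The obstruction}
Call a graph \emph{signed} if each vertex is positive or negative, and each
edge is directed from a positive vertex to a negative one.

\begin{proposition}
Let $\Gamma$ be a finite connected signed graph with a filling over its
universal cover. Then $\Gamma$ has at most twice as many edges as vertices.
\end{proposition}

This is proved in Sections 7 and 8.

\section{Nonamenable groups}

\proc{Labeled graphs}
Given labels in $\pi$ on the edges of a directed graph, the product along a
path uses the inverse label when an edge is traversed backward.

\begin{lemma}
A nonamenable group $\pi$ has a finite symmetric subset $\Sigma$ with the
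following property. For each $r$ there are $L\ge2$ and a finite connected signed
graph $\Gamma$, labeled by $\Sigma$, such that:
\begin{enumerate}
\item $\Gamma$ has girth greater than $2L$, and more than twice as many edges
as vertices;
\item the product along a reduced path of length $n$ is nontrivial if
$1\le n\le2L$, and has word length greater than $2r$ if $L\le n\le2L$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Kesten's theorem \cite{Ke} some finitely supported symmetric probability
measure on $\pi$ has convolution norm less than $1$ on $\ell^2\pi$. A
convolution power $\mu$ has norm at most $1/100$, so $\mu^{*n}(g)\le100^{-n}$
for all $g$. Let $\Sigma$ be the support of $\mu$, and $b$ the number of
elements of word length at most $2r$. Choose $L\geq2$ with
$b\sum_{n\ge L}(6/100)^n<1/10$.

Take a finite 6--regular signed graph of girth greater than $2L$, for instance
a suitable cover of $K_{6,6}$. Say it has $N$ vertices. Label its edges
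independently according to $\mu$. The product along a reduced path of length
$n\le2L$ has distribution $\mu^{*n}$. So the probability that a given vertex
starts a path violating (2) is less than
$\sum_{n\ge1}(6/100)^n+1/10<1/4$. Choose a labeling in which the number $N'$ of
such vertices is less than $N/4$, and delete them. At least
$3N-6N'>2(N-N')$ edges remain. Some component is the required graph.
\end{proof}

\proc{Transferring a filling}
\begin{lemma}
If $\pi$ is good and nonamenable, then for large $r$ the graph of Lemma 6.1 has
a filling over its universal cover $\widetilde\Gamma$.
\end{lemma}

\begin{proof}
Take the filling of Lemma 5.2 over the Cayley graph. Choose $r\ge1$ so that the
disks at each $g\in\pi$ lie over the subgraph $B(g)$ spanned by the $r$--ball
about $g$. The labels define a map $\gamma$ from $\widetilde\Gamma$ to the
Cayley graph. It is equivariant for a homomorphism $\pi_1\Gamma\to\pi$.

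Form the disjoint union of the graphs $\{v\}\times B(\gamma v)$, over the
vertices $v$ of $\widetilde\Gamma$. Identify $(v,z)$ with $(v',z)$ whenever
$d(v,v')<L$. This is an equivalence relation. Indeed two steps lead to vertices
at distance less than $2L$ whose images are within $2r$, and by (2) their
distance is less than $L$. Call the quotient graph $\widetilde\Omega$. Each
$B(\gamma v)$ embeds in it. By (2) the map $v\mapsto(v,\gamma v)$ embeds
$\widetilde\Gamma$. By the girth condition $\pi_1\Gamma$ acts freely on
$\widetilde\Omega$, with a finite quotient $\Omega\supset\Gamma$.

For each test word at $v\in\widetilde\Gamma$, copy the corresponding disk at
$\gamma v$ into $X_{\widetilde\Omega}$, using $\{v\}\times B(\gamma v)$. This
family is equivariant. Disks belonging to $v\ne v'$ are disjoint: if
$d(v,v')\ge L$ they lie over disjoint subgraphs, and otherwise
$\gamma v\ne\gamma v'$, so they are already disjoint over the Cayley graph.

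Finally, $X_\Omega$ is obtained from $X_\Gamma$ by adding 0-- and 1--handles
away from the boundary loops of these disks. Add an external collar to
$X_\Gamma$, and extend the disks across it as products. Embed the cores of the
added handles in the collar, missing these annuli by general position. Since
$\pi_1\partial X_\Gamma\to\pi_1\Gamma$ is onto, we can choose their homotopy
classes so that the cover corresponding to $\widetilde\Gamma$ restricts to the
one corresponding to $\widetilde\Omega$. Thickening the cores embeds $X_\Omega$
in the enlarged $X_\Gamma$, and carries the disks to a filling.
\end{proof}

\section{Walls and potentials}

Let $\Gamma$ be as in Proposition 5.3, and put $X=X_\Gamma$. We convert the
filling into the power series identities of Lemma 7.6, following the plan of
\cite{O1,O2}.

\proc{Cutting}
Map $\partial X_{\widetilde\Gamma}$ to the tree $\widetilde\Gamma$ by sending a
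thin collar of each $T_e$ onto $e$, and the rest of $K_v$ to $v$. Make the
disks piecewise linear, and send those belonging to $v$ to $v$. The tree is
contractible, so this extends equivariantly over $X_{\widetilde\Gamma}$. Make
the quotient map $X\to\Gamma$ transverse to the midpoints of the edges. The
\emph{wall} $Y_e$ is the component containing $T_e$ of the preimage of the
midpoint of $e$. It is a compact 3--manifold with boundary $T_e$, and it misses
the disks.

Let $\Theta\subset\partial X$ be the union of the loops $c_j$, the basing arcs,
and the disks $D^2\times1$ bounded by the $\alpha_e$. The inclusion
$\Theta\to X$ is a homotopy equivalence. Cut $X$ along the walls. The dual graph
of this decomposition is obtained from $\Gamma$ by possibly identifying
vertices. Its fundamental group is a quotient of $\pi_1\Theta$ in which the
$c_j$ die, hence of $\pi_1\Gamma$, so no vertices are identified. Thus there is
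one piece $V_v\supset K_v$ for each vertex, and the test words at $v$ are
trivial in $\pi_1V_v$. Let $V_\pm$ and $K_\pm$ be the unions of the pieces of
each sign, and put $\Theta_\pm=\Theta\cap V_\pm$.

The adjoint representation of $SL_2(\C)$ is irreducible, so there are matrices
$C_1,\dots,C_9$ whose adjoint actions span $\End(\mathfrak{sl}_2)$. Let $E$ be
the flat $\C^2$--bundle on $X$ that is trivialized over the basing arcs and the
$H_e$, and has holonomy $C_j$ on each $c_j$. All cohomology has coefficients in
$\End E$. Since $H^*(X,\Theta)=0$, the Mayer--Vietoris sequence gives
\begin{equation}\label{mv}
 H^i(V_+,\Theta_+)\oplus H^i(V_-,\Theta_-)\;\cong\;\bigoplus_eH^i(Y_e,\alpha_e).
\end{equation}

\proc{Representations}
Fix a nonzero traceless matrix $\eps$, and let $\Lambda=\C[t_e]/(t_e^2)$, with
one variable for each edge. We consider deformations of the holonomy of $E$ as
based representations into $GL_2$, with no quotient by conjugation:
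\begin{itemize}
\item of $\pi_1Y_e$, subject to $\alpha_e\mapsto1-t_e\eps$;
\item of the $\pi_1V_v$ with $v$ positive, subject to $c_j\mapsto C_j$ and
$\alpha_e\mapsto1-t_e\eps$;
\item of the $\pi_1V_v$ with $v$ negative, subject to $c_j\mapsto C_j$.
\end{itemize}
The universal deformations are defined over rings $R_e/J_e$, $R_+/\fr_+$ and
$R_-/\fr_-$, where
\[
 R_e=\C[[y_e,t_e]]/(t_e^2),\qquad R_+=\Lambda[[x_+]],\qquad R_-=\C[[x_-]].
\]
We take minimal presentations. So the tuples $y_e$ and $x_\pm$ are coordinates
on $H^1(Y_e,\alpha_e)$ and $H^1(V_\pm,\Theta_\pm)$, and the ideals lie in
$\fm^2+(t)$. Here $\fm$ denotes the maximal ideal of the ring at hand.

Restriction to the walls lifts to homomorphisms $\phi_\pm\colon R_e\to R_\pm$
with $\phi_+(t_e)=t_e$ and $\phi_-(t_e)=0$. Write $y=(y_e)_e$. By \eqref{mv},
the linear parts of $\phi_+(y)$ and $\phi_-(y)$ at $t=0$ together form an
isomorphism onto $y$--space. We also write $\beta_e$ for its holonomy matrix.

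\begin{lemma}
Let $i,j,k$ be distinct edges at a vertex $v$. If $v$ is positive, then
$t_it_jt_k\in\fr_+$. If $v$ is negative, then
$\tr(\eps\beta_i)\tr(\eps\beta_j)\tr(\eps\beta_k)=0$ in $R_-/\fr_-$.
\end{lemma}

\begin{proof}
Work in $R_\pm/\fr_\pm$. Write the holonomies of the three longitudes as scalar
units times $1+X_n$, with $X_n$ traceless, $n=1,2,3$. Let $\fa_n\subset\fm$ be
the ideal generated by the entries of $X_n$, and put $\fa=\fa_1\fa_2\fa_3$.
Scalars cancel in $w$, and each nonconstant monomial in the expansion of $w$
contains all three letters. So the test words give
\[
 [L_1X_1,[L_2X_2,L_3X_3]]\equiv0\pmod{\fm\fa}
\]
whenever each $L_n$ is conjugation by one of the $C_j$. By linearity this holds
for all $L_n\in\End(\mathfrak{sl}_2)$. Taking the $L_n$ of rank one gives
$\fa=\fm\fa$, so $\fa=0$. Both claims follow.
\end{proof}

\proc{The Chern--Simons integral}
A connection over a complete local $\C$--algebra $R$ means $d+A$, where $d$ is
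the flat connection of $E$, and $A$ is an $\End E$--valued 1--form with
coefficients in $\fm$ (completed tensor product). Its curvature is
$F=dA+A\wedge A$. Gauge transformations are congruent to $1$ modulo $\fm$.
Holonomy identifies flat connections, modulo gauge transformations trivial at
the basepoint, with deformations of the representation \cite[Section 6]{GM}. We
say that a form lies in an ideal if its coefficients do.

Let $a$ and $b$ be the pullbacks, from the two factors of $T_e$, of a 1--form
on $S^1$ with integral $1$ and small support near $-1$. They extend as closed
forms over the initial and terminal solid torus respectively. We arrange that
their supports there miss $\Theta$, except for $\alpha_e$, and miss the
attaching balls. Orient the walls as boundary of $V_+$, and orient $X$ so that
$\int_{T_e}a\wedge b=1$.

A connection on $Y_e$ is \emph{standard} if its pullback to $T_e$ is
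$t\eps a+ub$, with $t\in\fm$ and $u$ a matrix over $\fm$. For these put
\[
 \cS(A)=\int_{Y_e}\tr\bigl(\tfrac12A\wedge dA+\tfrac13A\wedge A\wedge A\bigr)
 +\tfrac12t\tr(\eps u).
\]
By Stokes' theorem its variation among standard connections is
\begin{equation}\label{var}
 \delta\cS=\int_{Y_e}\tr(\delta A\wedge F)+\tr(\eps u)\,\delta t.
\end{equation}
With the Bianchi identity, this shows that $\cS$ is invariant under gauge
transformations that are trivial on $T_e$.

Suppose $A,A'$ are standard with the same $t$, and are flat with the same based
holonomy modulo an ideal $\fr$. Modulo $\fr$ they agree on $T_e$, so the based
gauge transformation relating them is trivial there. Lift it to $R$, keeping it
trivial on $T_e$, and apply it. Then $\eta=A'-A$ lies in $\fr$, and is a
multiple of $b$ on $T_e$. Integrating \eqref{var} along $A+s\eta$ gives
\begin{equation}\label{square}
 \cS(A')\equiv\cS(A)\pmod{\fr^2}.
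\end{equation}

The universal deformation on $Y_e$ is the holonomy of a standard flat
connection over $R_e/J_e$, with $t=t_e$ and $\beta_e=\exp(-u)$. Lift it to a
standard connection $A_e$ over $R_e$, and write
$S_e=\cS(A_e)=S_e^0(y_e)+t_eS_e^1(y_e)$. Let $J_e^0$ be the image of $J_e$ at
$t_e=0$. By \eqref{var} the $y_e$--derivatives of $S_e$ lie in $J_e$. In
particular $S_e^0\in\fm^3$. Also by \eqref{var}, at $t_e=0$,
\begin{equation}\label{first}
 S_e^1\equiv\tr(\eps u)\equiv-\tr(\eps\beta_e)\pmod{J_e^0+(u)^2},
\end{equation}
where $(u)$ is the ideal generated by the entries of $u$.

\proc{The gradient ideals}
\begin{lemma}
For each sign, $\sum_e\phi_\pm(S_e)\in\fr_\pm^2$, and the images under
$\phi_\pm$ of the $y$--derivatives of the $S_e$ generate $\fr_\pm$. The
derivatives of $S_e^0$ generate $J_e^0$.
\end{lemma}

\begin{proof}
Drop the sign. Choose a connection $A$ on $V$ over $R$ which, modulo $\fr$, is
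flat with the universal holonomy. After a gauge transformation and a choice of
lift, its pullback to $K$ is exactly $\sum t_e\eps a$ in the positive case, and
$\sum u_eb$ for suitable $u_e$ in the negative case. The summands have disjoint
supports, so both $F$ and the Chern--Simons form vanish on $K$. The boundary
terms $t\tr(\eps u)$ vanish too. By Stokes' theorem
\[
 \sum_e\cS(A|_{Y_e})=\pm\tfrac12\int_V\tr(F\wedge F)\in\fr^2.
\]
Comparing $A|_{Y_e}$ with $\phi(A_e)$ by \eqref{square} proves the first claim.

Let $\xi_j$ be the derivative of $A_e$ at the origin with respect to the $j$th
coordinate of $y_e$. These forms are closed and are multiples of $b$ on $T_e$.
Their classes span the kernel of $H^1(Y_e)\to H^1(\alpha_e)$. Modulo $\fm\fr$,
the curvatures of $\phi(A_e)$ and $A|_{Y_e}$ differ by $d\eta$, with $\eta$ as
in 7.3. This pairs trivially with $\xi_j$, since $b\wedge b=0$. Hence
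\[
 \phi(\partial_jS_e)\equiv\int_{Y_e}\tr(\xi_j\wedge F)\pmod{\fm\fr}.
\]
Let $\lambda\colon\fr/\fm\fr\to\C$ be linear and vanish on all these elements.
By Nakayama's lemma it suffices to show $\lambda=0$.

The 2--form $\lambda(F)$ is closed by the Bianchi identity, and vanishes on
$K$. Its class in $H^2(Y_e,T_e)$ annihilates the kernel of
$H^1(Y_e)\to H^1(\alpha_e)$. By Lefschetz duality this class is the coboundary
of a matrix multiple of $b$. So it vanishes in $H^2(Y_e,\alpha_e)$, and by
\eqref{mv} the class of $\lambda(F)$ in $H^2(V,\Theta\cap V)$ is zero.

Let $\fr'\subset\fr$ be the kernel of $\lambda$. Subtracting a relative
primitive of $\lambda(F)$ makes $A$ flat over $R/\fr'$, without changing it
modulo $\fr$ or changing the prescribed holonomies. By universality,
$R/\fr'\to R/\fr$ has a section that respects the $t_e$. The section is onto
because $\fr\subset\fm^2+(t)$. So $\fr'=\fr$ and $\lambda=0$.

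The last claim follows from the same argument at $t_e=0$, with
$(Y_e,T_e,\alpha_e)$ in place of $(V,K,\Theta\cap V)$.
\end{proof}

\proc{Algebraic potentials}
Fix an edge and drop it from the notation. The representations of $\pi_1Y$ with
$\alpha\mapsto1$ form an affine scheme. Near the holonomy of $E$ it lies in a
smooth variety with the same tangent space. Let $\cO$ be the local ring of this
variety, and $I\subset\cO$ the ideal of the scheme. We may take $y$ to be local
coordinates in $\cO$, so that $\widehat\cO=\C[[y]]$ and $J^0=I\widehat\cO$.

\begin{lemma}
There is $P\in\cO$ with $S^0-P\in(J^0)^2$.
\end{lemma}

\begin{proof}
Fill $T$ with a solid torus in which $\alpha$ bounds, to get a closed manifold
$\bar Y$. At $t=0$ the connection extends by $ub$, with the same Chern--Simons
integral. As in \eqref{square}, any other lift of the universal flat connection
has the same integral modulo $(J^0)^2$. We choose a convenient lift.

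The universal flat bundle has locally constant transition matrices in
$GL_2(\cO/I)$. A partition of unity presents it as the image of an idempotent
matrix $\Pi$ over the algebraic tensor product $C^\infty(\bar Y)\otimes\cO/I$,
with connection $\Pi d+\omega$. Idempotents lift through nilpotent ideals, so
we can lift $\Pi$ and $\omega=\Pi\omega\Pi$ compatibly to all $\cO/I^n$. Let
$d$ differentiate in $y$ as well. Write $F$ for the component of the curvature
along $\bar Y$, and $F_j$ for the contraction of its mixed component with
$\partial_j$. Then $\sigma_j=\int\tr(F_j\wedge F)$ lies in the $I$--adic
completion of $\cO$.

Over $\widehat\cO$ the bundle is isomorphic to the constant family $E$. The
connection becomes $d+A+\sum\chi_jdy_j$, and $F_j=\partial_jA-d_A\chi_j$. By
the Bianchi identity $\sigma_j=\partial_jS$, where $S$ is the Chern--Simons
integral of $A$. Thus $S\equiv S^0$ modulo $(J^0)^2$, and each $\partial_jS$
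lies in $J^0$ and in $\cO+(J^0)^n$ for every $n$. Consequently all derivatives
of $S$ of positive order lie in $\cO+J^0$.

Let $\fp_1,\dots,\fp_s$ be the associated primes of $I^2$, and choose $n$ so
that the symbolic powers satisfy $\bigcap\fp_i^{(n)}\subset I^2$. Consider the
ring homomorphism given by Taylor expansion,
\[
 \tau\colon\cO\to N=\bigoplus_i(\cO/\fp_i)[z]/(z)^n,\qquad
 f\mapsto\sum_{|\nu|<n}\partial^\nu f\,z^\nu/\nu!\,.
\]
Its kernel is $\bigcap\fp_i^{(n)}$, by the Zariski--Nagata theorem
\cite[Theorem 3.6]{DGJ}. Filtering by powers of $z$ shows that $\tau$ makes $N$
a finite $\cO$--module, and that its completion $\hat\tau$ is Taylor expansion
on $\widehat\cO$.

A power series over $\C$ with no constant term lies in the radical of its
gradient ideal, and $\fp_i\widehat\cO$ is a radical ideal containing $J^0$. So
$S\in\fp_i\widehat\cO$. With what we know about its derivatives, this gives
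$\hat\tau(S)\in N$. The cokernel of $\tau$ injects into its completion, so
$\hat\tau(S)=\tau(P)$ for some $P\in\cO$. Then
$S-P\in(\ker\tau)\widehat\cO\subset(J^0)^2$.
\end{proof}

\proc{Exact identities}
We use a standard correction. Let $R$ be a complete local ring, let
$\Psi\in R[[y]]$ have its coefficients of degree one and two in $\fm$, and let
$z$ be a tuple in $\fm$. Put $v=\nabla\Psi(z)$.
\begin{quote}
$(*)$\quad If $h\in(v)^2$, there is $z'\equiv z$ modulo $(v)$ with
$\Psi(z')=\Psi(z)+h$ and $(\nabla\Psi(z'))=(v)$.
\end{quote}
To see this, write $h=v^TCv$ and
$\Psi(z+\zeta)=\Psi(z)+v^T\zeta+\zeta^TH(\zeta)\zeta$. The matrix $H(\zeta)$
has entries in $\fm$ when $\zeta$ does. So $M=C-M^TH(Mv)M$ can be solved for a
matrix $M$ by iteration, and we put $z'=z+Mv$. The gradient changes by elements
of $\fm\cdot(v)$.

Let $P_e\in\cO_e$ be given by Lemma 7.5, and let $p_e\in\cO_e$ be a lift of
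$-\tr(\eps\beta_e)$. Put
\[
 \Psi(y,t)=\sum_e\bigl(P_e(y_e)+t_ep_e(y_e)\bigr).
\]
Gradients are taken in $y$ only.

\begin{lemma}
There are tuples $y^\pm$ in the maximal ideals of $R_\pm$ such that:
\begin{enumerate}
\item their linear parts at $t=0$ together form an isomorphism onto $y$--space;
\item $\Psi(y^+,t)=0$ and $\Psi(y^-,0)=0$;
\item $t_it_jt_k\in(\nabla\Psi(y^+,t))$ for distinct edges $i,j,k$ at a
positive vertex;
\item $(p_ip_jp_k)(y^-)\in(\nabla\Psi(y^-,0))$ for distinct edges $i,j,k$ at a
negative vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider one edge. Since $J^0\subset\fm^2$, Lemmas 7.4 and 7.5 give
$P\in\fm^3$ and $(\nabla P)=J^0$. By $(*)$ there are coordinates $y'\equiv y$
modulo $J^0$ with $S^0=P(y')$. By \eqref{first},
$S^1=p(y')+c\cdot\nabla P(y')+q$ for some tuple $c$ and some $q\in(u)^2$. In the
coordinates $y''=y'+tc$ we therefore have
\[
 S=P(y'')+tp(y'')+tq.
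\]
The error $tq$ is killed by $\phi_-$. Since $\beta$ is nullhomotopic in $K_+$,
we have $\phi_+(u)\equiv0$ modulo $\fr_+$. So $\phi_+$ sends $tq$ into
$\fr_+^2$ and its gradient into $\fm\fr_+$.

Lemma 7.4 now shows that, at $\phi_\pm(y'')$, the value of $\Psi$ lies in
$\fr_\pm^2$ and its gradient generates $\fr_\pm$. Apply $(*)$ to make the value
zero. This changes the tuple only modulo $\fr_\pm\subset\fm^2+(t)$, so (1), (3)
and (4) follow from 7.2.
\end{proof}

\section{Proof of Theorem B}

\proc{Reduction modulo a prime}
The $P_e$, $p_e$ and their derivatives are regular functions on varieties
\'etale over the $y_e$--spaces. Hence conditions (2)--(4) of Lemma 7.6 are
finitely many polynomial equations. The unknowns are $y^\pm$, regarded as
points of these varieties, and the coefficients in the ideal memberships,
including those of the $t_e^2$. By Artin's theorem \cite[Theorem 1.10]{Ar}, a
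formal solution can be approximated to any order by algebraic power series. We
take such a solution with the same constant and linear terms.

An algebraic power series is a regular function on an \'etale neighborhood of
the origin. By the implicit function theorem its coefficients lie in a finitely
generated subring of $\C$. Choose one such ring for all our series, invert the
determinant in (1), and divide by a maximal ideal. Then (1)--(4) hold over a
finite field $\Bbbk$, say of characteristic $\ell$. From now on $\Lambda$ is
defined over $\Bbbk$.

\proc{Two classes}
Let $\Omega_e$ be the de Rham algebra of $\Bbbk[y_e]$ modulo the $\ell$th
powers of the variables, and put $\Omega=\bigotimes\Omega_e$. These are finite
dimensional, and $d$ is defined on them. Let $\int\colon\Omega\to\Bbbk$ take the
coefficient of $\prod y_j^{\ell-1}dy_j$, the product being over all the
variables. It vanishes on exact forms. On $\Omega\otimes\Lambda$ there is a
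second differential $Q_t=d\Psi\wedge$, which anticommutes with $d$. Write $Q$
for its value at $t=0$. Multiplication by $\partial_j\Psi$ is nullhomotopic for
$Q_t$, the homotopy being contraction with $\partial_j$.

By (1), substitution of $y^+$ maps $\Lambda[[y]]$ onto $\Lambda[[x_+]]$, with
kernel generated by part of a coordinate system $f_1,\dots,f_m$. Likewise $y^-$
is cut out by $g_1,\dots,g_n$. At $t=0$ the $f_i$ and $g_i$ together form a
coordinate system. Put
\[
 \omega_+=\prod_if_i^{\ell-1}df_i\in\Omega\otimes\Lambda,\qquad
 \omega_-=\prod_ig_i^{\ell-1}dg_i\in\Omega.
\]
Both are $d$--closed. We have $f_i^\ell=0$ in $\Omega\otimes\Lambda$, so $f_i$
and $df_i$ annihilate $\omega_+$. By (2), $\Psi\in(f)$, and hence
$Q_t\omega_+=0$. Similarly $Q\omega_-=0$. By (3) and (4),
\begin{equation}\label{exact}
 t_it_jt_k\,\omega_+\in\operatorname{im}Q_t,\qquad
 p_ip_jp_k\,\omega_-\in\operatorname{im}Q,
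\end{equation}
for distinct edges at a positive or a negative vertex respectively.

The ideal generated by the $\ell$th powers of the coordinates does not depend
on the coordinate system. So at $t=0$ the product of all the $f_i^{\ell-1}$ and
$g_i^{\ell-1}$ spans the socle of the truncated polynomial ring. Therefore the
functional $\theta(z)=\int\omega_+|_{t=0}\wedge z$ has $\theta(\omega_-)\ne0$.
It vanishes on the images of both $Q$ and $d$.

\proc{Dividing the edges}
Let $M_e$ be the cohomology of $\Omega_e$ under $dP_e\wedge$. Both $d$ and
multiplication by $p_e$ act on it. Let $\bar M_e$ be the cohomology of $M_e$
under $d$. By the K\"unneth formula $\omega_-$ has a class in $\bigotimes M_e$,
and then a class $\bar\omega\in\bigotimes\bar M_e$. The functional $\theta$
descends to the latter space.

Let $N_e\subset M_e$ be the kernel of $p_e$. Then $W_e=N_e+dN_e$ is a
subcomplex for $d$. Let $\bar N_e\subset\bar M_e$ be the image of its
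cohomology. Every class in $\bar N_e$ is represented by a $d$--closed element
of $N_e$, and $\bar M_e/\bar N_e$ injects into the cohomology of $M_e/W_e$.

Let $i,j,k$ be distinct edges at a negative vertex. By \eqref{exact}, the class
of $\omega_-$ dies when the factors $M_i,M_j,M_k$ are all divided by their
subspaces $N$, and so also when they are divided by their subcomplexes $W$. By
the K\"unneth formula, $\bar\omega$ dies when $\bar M_i,\bar M_j,\bar M_k$ are
all divided by their subspaces $\bar N$.

Choose a homogeneous basis of each $\bar M_e$ that contains a basis of
$\bar N_e$, and expand $\bar\omega$. Some basis tensor $\bigotimes\bar z_e$
occurs with nonzero coefficient and is not killed by $\theta$. Call an edge $e$
\emph{positive} if $\bar z_e\in\bar N_e$, and \emph{negative} otherwise. By the
previous paragraph, a negative vertex meets at most two negative edges.

Now suppose a positive vertex meets three positive edges $i,j,k$. Represent
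each $\bar z_e$ by a $Q$--cycle $z_e\in\Omega_e$ whose class in $M_e$ is
$d$--closed, and lies in $N_e$ if $e$ is positive. For such $e$,
\[
 dp_e\wedge z_e=d(p_ez_e)-p_e\,dz_e
\]
vanishes in $M_e$. So $z_e$ extends to a cycle $z_e+t_ez_e'$ for
$(dP_e+t_e\,dp_e)\wedge$. Set all the $t_e$ except $t_i,t_j,t_k$ to zero. Let
$z(t)$ be the tensor product of these three extensions and the remaining $z_e$.
It is a $Q_t$--cycle. The element $\int\omega_+\wedge z(t)$ of
$\Bbbk[t_i,t_j,t_k]/(t_i^2,t_j^2,t_k^2)$ has nonzero constant term, so it is a
unit. By \eqref{exact} it is annihilated by $t_it_jt_k$, which is absurd.

So a positive vertex meets at most two positive edges. Assign each edge to its
endpoint of the same sign. Each vertex receives at most two edges, which proves
Proposition 5.3.

\proc{Conclusion}
If Theorem B failed for a nonamenable group, Lemma 1.3 would hold for that
group. Lemmas 5.2, 6.1 and 6.2 would then give a finite connected signed graph,
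with a filling over its universal cover and more than twice as many edges as
vertices. This contradicts Proposition 5.3. \qed

\end{document}
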